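\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand\qq{\mathbf{Q}}
\newcommand\zz{\mathbf{Z}}
\newcommand\rr{\mathbf{R}}
\newcommand\cc{\mathbf{C}}
\newcommand\aaa{\mathbf{A}}
\newcommand\pp{\mathbf{P}}
\newcommand\LL{\mathbf{L}}
\newcommand\one{\mathbf{1}}
\newcommand\gm{\mathbf{G}_m}
\newcommand\sM{\mathcal{M}}
\newcommand\sB{\mathcal{B}}
\newcommand\sC{\mathcal{C}}
\newcommand\sD{\mathcal{D}}
\newcommand\sO{\mathcal{O}}
\newcommand\DM{\mathrm{DM}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
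\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}

\title{Rational homotopy types of quasi-projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to Morgan's theorem on the rational homotopy types of smooth complex varieties. In any finite range of degrees, and up to a factor which is a product of Eilenberg--MacLane spaces, a simply connected space has the rational homotopy type of a quasi-projective manifold without logarithmic forms if and only if its minimal model carries polarizable Hodge structures with the expected Hodge numbers. The proof uses the Hodge conjecture for CM abelian varieties to lift the minimal model to motives, and an $h$-principle to realize its Postnikov tower by algebraic varieties.
\end{abstract}

\maketitle

\section{Introduction}

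Let $Y$ be a simply connected space with finitely generated homotopy groups, and let $N\geq 2$. We write $\sM_N(Y)$ for the subalgebra of the Sullivan minimal model of $Y$ generated in degrees at most $N$. Two such spaces have the same \textbf{rational $N$-type} if these algebras are isomorphic. By a \textbf{quasi-projective manifold} we mean a connected smooth quasi-projective complex variety. This paper is about which rational $N$-types belong to quasi-projective manifolds.

The basic restriction comes from Hodge theory. Define a \textbf{Hodge algebra} to be a commutative differential graded algebra over $\qq$ in which each graded piece is a finite direct sum of polarizable pure Hodge structures, and in which the product and the differential are morphisms of Hodge structures. Morgan \cite{Mo}, extending \cite{DGMS}, proved that the rational homotopy type of a quasi-projective manifold $V$ is given by a Hodge algebra. It is the Gysin model of a normal crossing compactification $V=\bar V\setminus D$. By Deligne \cite{De}, the Hodge types $(p,q)$ occurring in $H^k(V)$ satisfy
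\begin{equation}\label{weak}
p\leq k,\qquad q\leq k,\qquad p+q\geq k,
\end{equation}
and the types with $p=k$ are accounted for by $F^kH^k(V)=H^0(\bar V,\Omega^k(\log D))$. We say that $V$ has \textbf{no logarithmic forms up to degree $N$} if this space is zero for $1\leq k\leq N$. Examples are the rationally connected projective manifolds, and the complements of closed subsets of codimension at least two in them. For such $V$ and $1\leq k\leq N$, the bounds become
\begin{equation}\label{strict}
p<k,\qquad q<k,\qquad p+q\geq k.
\end{equation}
We call a Hodge algebra \textbf{admissible} if its piece of degree $k$ satisfies (\ref{strict}) for every $k>0$.

When $b_1(V)>0$, the cohomology jump loci give further restrictions. Budur and Wang \cite{BW} showed that these loci are linear for all quasi-compact K\"ahler manifolds, and that their linearity near the trivial character is forced by the existence of a finite model such as Morgan's. With Voisin's examples \cite{Vo} in mind, they asked whether a quasi-compact K\"ahler manifold can fail to be homotopy equivalent to a quasi-projective one. Behind this question is the problem of describing the homotopy types of quasi-projective manifolds; see also \cite{HW}. In the simply connected case the jump loci say nothing, and one wants to know how close Morgan's condition is to being sufficient. The existence results that we know in the literature treat particular families, such as classifying spaces \cite{Ek}, and spheres and suspensions \cite{ADF,ADO}.

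Our main result is the following converse to Morgan's theorem.

\begin{theorem}\label{main}
Let $Y$ be a simply connected space with finitely generated homotopy groups, and let $N\geq2$. The following are equivalent.
\begin{enumerate}
\item There are a finite product $K$ of spaces $K(\zz,k)$ with $2\leq k\leq N$, and a simply connected quasi-projective manifold $V$ with no logarithmic forms up to degree $N$, such that $V$ and $Y\times K$ have the same rational $N$-type.
\item The algebra $\sM_N(Y)$ has the structure of an admissible Hodge algebra.
\end{enumerate}
If these conditions hold, then $V$ can be chosen affine and rational.
\end{theorem}

Multiplying by $K$ adds to the minimal model some closed generators which appear in no differential. It creates no new Whitehead products or $k$-invariants, and the implication (1)$\Rightarrow$(2) shows that it cannot hide a Hodge-theoretic obstruction. No assumption is made on the parity of the weights or on the level of the Hodge structures. This matters, since the algebra can force both. For instance, a relation $x^3=ab\neq 0$ with $\deg x=2$ and $\deg a=\deg b=3$ already forces classes of odd weight.

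For formal spaces the theorem gives a statement about cohomology rings. It shows that nothing like the hard Lefschetz theorem or the Hodge index theorem survives for affine manifolds, apart from the polarizability of each group separately.

\begin{cor}\label{rings}
Let $H$ be an admissible Hodge algebra with zero differential and $H^0=\qq$. For every $N$ there are a smooth rational affine variety $V$ and a free graded commutative algebra $\Lambda U$ such that the rings $H^*(V,\qq)$ and $H\otimes\Lambda U$ are isomorphic in degrees at most $N$.
\end{cor}

Some condition on logarithmic forms is necessary. The theorem becomes false if one allows all $V$ and replaces (\ref{strict}) by the bounds (\ref{weak}) on cohomology.

\begin{prop}\label{sharp}
The closed manifold $Y=\cc\pp^4\,\#\,\cc\pp^4\,\#\,(S^3\times S^5)$ is formal, and its cohomology is a Hodge algebra satisfying (\ref{weak}). For $N\geq8$, no product $Y\times K$ as above has the rational $N$-type of a simply connected quasi-projective manifold.
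\end{prop}

The other limitations of Theorem \ref{main} are that it is rational, that it concerns a finite range of degrees, and that it involves $K$. Our factor $K$ depends on $N$. It appears because a direct summand of the motive of a variety need not be the motive of a variety, and we do not know how to remove it.

\begin{question}
Does Theorem \ref{main} hold with $K$ equal to a point?
\end{question}

The passage from Hodge theory to geometry rests on the following recent theorem, which we use only in Lemma \ref{chow}.

\begin{theorem}[\cite{OAI}]\label{hodge}
On a complex abelian variety with complex multiplication, every rational Hodge class is a rational linear combination of classes of algebraic cycles.
\end{theorem}

Condition (2) only asks for some Hodge structure, so we may replace a given one by one of CM type. This is done in Section \ref{alg}, where we also prove (1)$\Rightarrow$(2). In Section \ref{mot} we lift the whole minimal model to a commutative algebra in Voevodsky's category of motives. We then realize its generators one at a time. A generator whose weight exceeds its degree kills a motivic cohomology class. In Section \ref{frames} we write this class as a Chern class of a vector bundle on $X\times Z$, where $Z$ is a product of smooth and nodal curves, and kill it by passing to a space of frames along $Z$. The inequalities (\ref{strict}) turn out to be exactly the dimension condition needed for this. A generator whose weight equals its degree is closed, and in Section \ref{sym} we realize it by a simply connected substitute for a symmetric product. The proofs are completed in Section \ref{end}.

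\section{Hodge algebras}\label{alg}

Cohomology has rational coefficients, and $A(X)$ is Sullivan's algebra of polynomial forms on $X$ \cite{Su}. A morphism of differential algebras is an \textbf{$N$-equivalence} if it is bijective on $H^i$ for $i\leq N$ and injective on $H^{N+1}$. Given a linear map $\xi$ from a vector space $H$ to the cocycles of degree $k+1$ of an algebra $A$, we write $A\otimes_\xi\Lambda H$ for the extension with $H$ in degree $k$ and $d|_H=\xi$. Such extensions preserve $N$-equivalences. All minimal algebras below are generated by finitely many elements of degree at least two.

\begin{lemma}\label{minimal}
Let $A$ be a Hodge algebra with $H^0(A)=\qq$ and $H^1(A)=0$. Then the part $\sM$ of its minimal model generated in degrees at most $N$ is a Hodge algebra. It is admissible if $H^k(A)$ satisfies (\ref{strict}) for $1\leq k\leq N$.
\end{lemma}

\begin{proof}
Finite sums of polarizable Hodge structures form a semisimple tensor category. So the usual construction of the minimal model can be carried out inside this category, and $H^k(\sM)=H^k(A)$ as Hodge structures for $k\leq N$.

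Let $H$ be a simple Hodge structure of generators of degree $k$, and assume by induction that the generators of lower degree satisfy (\ref{strict}). If $dH=0$, then $H$ embeds in $H^k(A)$. Otherwise $d$ embeds $H$ in a sum of products of at least two generators of lower degree, of total degree $k+1$. The types of such a product satisfy $p,q\leq k-1$ and $p+q\geq k+1$. In both cases $H$ satisfies (\ref{strict}).
\end{proof}

The automorphism group of a minimal algebra is a linear algebraic group over $\qq$. It acts on the indecomposables with unipotent kernel. If the algebra is a Hodge algebra, its Mumford--Tate group is a connected reductive subgroup of the automorphism group.

\begin{lemma}\label{cancel}
Let $\sM_0$ be a minimal algebra with no tensor factor of the form $(\Lambda z,0)$, and let $\sB=\sM_0\otimes(\Lambda U,0)$ be a minimal algebra. For any Hodge algebra structure on $\sB$, there is an automorphism of $\sB$ carrying $\sM_0$ to a Hodge subalgebra.
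\end{lemma}

\begin{proof}
Let $\lambda:\gm\to\Aut(\sB)$ act trivially on $\sM_0$ and by scalars on $U$. Choose a Levi subgroup $R$ of the identity component of $\Aut(\sB)$ containing the image of $\lambda$. We claim that $\lambda$ is central in $R$.

The group $R$ acts faithfully on the space $Q$ of indecomposables, where $\lambda$ has weights $0$ and $1$. If $\lambda$ is not central, then $R$ has roots of $\lambda$-weight $\pm1$. Hence there are derivations $\theta_\pm$ of $\sB$, of degree zero and $\lambda$-weight $\pm1$, commuting with $d$, such that $\tr_Q(\theta_+\theta_-)\neq0$. Let $u_i$ be a homogeneous basis of $U$. Then $\theta_-$ kills $\sM_0$, and each $\theta_-u_i$ is a cocycle of $\sM_0$. On $\sM_0$ we have $\theta_+=\sum u_i\theta_i$, where $\theta_i$ is a derivation of $\sM_0$ of degree $-\deg u_i$ with $[d,\theta_i]=0$. The trace above equals $\sum\theta_i(\theta_-u_i)$.

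We conclude that $\sM_0$ has a cocycle $z$ and a derivation $\theta$ of negative degree with $[d,\theta]=0$ and $\theta z=1$. As in \cite{Op}, the formula
$$a\longmapsto\sum_{n\geq0}\frac{(-1)^n}{n!}\,z^n\theta^n(a)$$
defines an endomorphism of the differential algebra $\sM_0$. (The sum has two terms if $z$ is odd.) It kills $z$ and is the identity modulo $z$. It therefore gives a morphism $\sM_0/(z)\otimes(\Lambda z,0)\to\sM_0$ which is bijective on indecomposables, hence an isomorphism. This contradicts the hypothesis and proves the claim.

It follows that $R$ preserves $\sM_0$, the algebra of invariants of $\lambda$. By Mostow's theorem, the Mumford--Tate group of $\sB$ is conjugate over $\qq$ to a subgroup of $R$.
\end{proof}

\begin{proof}[Proof of (1)$\Rightarrow$(2) in Theorem \ref{main}]
By \cite[\S\S9--10]{Mo}, the algebra $A(V)$ has the same minimal model as the rational Gysin model, a Hodge algebra with cohomology $\Gr^WH^*(V)$. By Lemma \ref{minimal}, $\sM_N(V)$ is an admissible Hodge algebra.

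Write $\sM_N(Y)=\sM_0\otimes(\Lambda U_0,0)$, where $\sM_0$ has no factor $(\Lambda z,0)$. Then $\sM_N(V)$ is isomorphic to $\sM_0\otimes(\Lambda U,0)$ for some $U$. By Lemma \ref{cancel}, $\sM_0$ has an admissible Hodge structure. Give the elements of degree $k$ in $U_0$ the type $(k-1,k-1)$.
\end{proof}

A \textbf{CM Hodge structure} is a finite sum of polarizable Hodge structures whose Mumford--Tate group is a torus. The next lemma is Mumford's argument for the existence of CM points \cite{Mu}.

\begin{lemma}\label{cm}
A minimal algebra with an admissible Hodge structure also has an admissible Hodge structure whose Mumford--Tate group is a torus.
\end{lemma}

\begin{proof}
Let $G$ be the Mumford--Tate group, and let $\rho:\mathbf S\to G_\rr$ define the Hodge structure. A maximal torus of $G_\rr$ containing the image of $\rho$ is the centralizer of a regular semisimple element of the Lie algebra. The centralizer of a nearby rational element is defined over $\qq$, and it is conjugate to the first torus by some $g$ in the identity component of $G(\rr)$. So $g\rho g^{-1}$ factors through a torus defined over $\qq$. It has the same Hodge numbers as $\rho$, and the same weight decomposition, since the weight cocharacter is central. The group $G$ preserves each polarization up to a character, which is positive on $g$. Thus the new Hodge structures are polarizable.
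\end{proof}

\section{Motives of CM Hodge algebras}\label{mot}

Let $\DM$ be the symmetric monoidal stable $\infty$-category of motives over $\cc$ with rational coefficients. We write $h(X)$ for the cohomological motive of a variety $X$, possibly singular, and $\LL=\one(-1)[-2]$. We use the following standard facts \cite{CD,Ay,Ci,Iw}.

\begin{enumerate}
\item[(a)] The motive $h(X)$ is a commutative algebra, and $h(X\times X')=h(X)\otimes h(X')$. Motivic cohomology is $H^i(X,\qq(e))=\Hom(\one,h(X)(e)[i])$. The group $\Hom(\one,\one[i])$ is $\qq$ for $i=0$ and is zero otherwise.
\item[(b)] Chow motives form a full subcategory of the homotopy category of $\DM$. Finite correspondences between smooth varieties act on their motives.
\item[(c)] The Betti realization $\beta:\DM\to D(\qq)$ is symmetric monoidal and preserves colimits. There is a natural equivalence of commutative algebras $\beta h(X)\simeq A(X)$. Motivic Chern classes realize to topological ones.
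\item[(d)] There is a multiplicative Chern character $K_j(X)_\qq\to\bigoplus_eH^{2e-j}(X,\qq(e))$ for all $j\in\zz$. It factors through an isomorphism on homotopy $K$-theory, and so it is bijective if $X$ is smooth.
\end{enumerate}

For a number field $L$, let $\sC_L$ be the category of Chow motives with coefficients in $L$ which are direct summands of finite sums of motives $h(A)\otimes\LL^n$, with $A$ a CM abelian variety and $n\in\zz$. It is closed under tensor products and duals.

\begin{lemma}\label{chow}
The Hodge realization is a bijection from the isomorphism classes of objects of $\sC_L$ to the isomorphism classes of CM Hodge structures with coefficients in $L$. If $M\in\sC_\qq$ realizes to a simple effective Hodge structure of weight $b$, then $M$ is a direct summand of $h(P)$, where $P$ is a product of $b$ smooth projective curves.
\end{lemma}

\begin{proof}
We first recall an argument from \cite{Ab}. Let $H$ be a simple effective CM Hodge structure of weight $b$. If $b=0$ it is $\qq$. In general it is a summand of a Hodge structure $F_f$ of rank one over some CM field $F$, in which the line indexed by $\sigma:F\to\cc$ has type $(f(\sigma),f(\bar\sigma))$. Here $f\geq0$ and $f(\sigma)+f(\bar\sigma)=b$. Such a function is a sum of $b$ characteristic functions $f_i$ of CM types. Then $F_f=F_{f_1}\otimes_F\cdots\otimes_FF_{f_b}$, and $F_{f_i}=H^1(A_i)$ for a CM abelian variety $A_i$. So $H$ is a summand of $H^1(A_1)\otimes\cdots\otimes H^1(A_b)$. After Tate twists, every CM Hodge structure with coefficients in $L$ is therefore a summand of the realization of an object of $\sC_L$.

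By Theorem \ref{hodge}, applied to products of CM abelian varieties, the realization functor on $\sC_L$ is full. Motives of abelian varieties are finite-dimensional, so the homologically trivial endomorphisms of an object of $\sC_L$ form a nilpotent ideal \cite{Ki,AK}. Hence idempotents lift, and so do isomorphisms. This proves the first statement.

It also shows that $M$ is a summand of $h^1(A_1)\otimes\cdots\otimes h^1(A_b)$. Each $A_i$ is an isogeny factor of the Jacobian of a curve $P_i$, so $h^1(A_i)$ is a summand of $h(P_i)$.
\end{proof}

Now let $T$ be the Mumford--Tate torus of a CM Hodge structure. Every representation of $T$ is then a CM Hodge structure. At the level of ordinary categories, tensor sections of the realization functor are known from \cite{AK,OS}. To lift differential algebras we need a section which is coherent up to all higher homotopies. For a torus this can be done without knowing any vanishing of higher Chow groups.

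\begin{prop}\label{lift}
There is a colimit-preserving symmetric monoidal functor
$$\Phi:D(\Rep T)\to\DM$$
such that $\beta\Phi$ is equivalent, as a symmetric monoidal functor, to the forgetful functor. If $H$ is a representation of weight $w$, then $\Phi(H)[-w]$ lies in $\sC_\qq$ and has Hodge realization isomorphic to $H$.
\end{prop}

\begin{proof}
Let $L$ be a finite Galois extension of $\qq$ splitting $T$. A character $\chi$ of $T_L$ is a Hodge structure of rank one over $L$, of some weight $w$. Let $M_\chi\in\sC_L$ correspond to it under Lemma \ref{chow}, and put $I_\chi=M_\chi[w]$. By the same lemma,
$$I_0\cong\one,\qquad I_\chi\otimes I_{\chi'}\cong I_{\chi+\chi'},\qquad \sigma I_\chi\cong I_{\sigma\chi}\quad\text{for }\sigma\in\mathrm{Gal}(L/\qq).$$
We make no choice of these isomorphisms. The object $I_\chi$ is invertible, and $\beta I_\chi$ is $L$ placed in degree zero. By (a), its endomorphism complex is $L$. So $\beta$ restricts to an equivalence from the localizing subcategory $\langle I_\chi\rangle\subset\DM_L$ generated by $I_\chi$ to $D(L)$.

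Consider the category $\DM\otimes_{D(\qq)}D(\Rep T)$ of motives with an action of $T$. After extending scalars to $L$, its objects are families of objects of $\DM_L$ indexed by the characters $\chi$. Let $\sD$ be the full subcategory of objects whose $\chi$-component lies in $\langle I_\chi\rangle$ for every $\chi$. It contains the unit and is closed under colimits, retracts and tensor products. Realization gives a symmetric monoidal functor
$$\beta:\sD\to D(\Rep T).$$

This functor is fully faithful, as one checks after tensoring with the finite extension $L$. Let $W$ be an object of $D(\Rep T)$. Then $W\otimes L$ is the realization of a family $(x_\chi)$ with $x_\chi\in\langle I_\chi\rangle$. Since $\sigma I_\chi\cong I_{\sigma\chi}$, the restriction of scalars of this family to $\qq$ lies in $\sD$. Its realization contains $W$ as a summand. Hence $W$ is in the essential image, and the functor is an equivalence.

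Define $\Phi$ to be the inverse equivalence followed by forgetting the action of $T$. If $H$ has weight $w$, then $\Phi(H)[-w]\otimes L$ is the sum of the $M_\chi$ over the characters of $H\otimes L$, with multiplicities. The motive $\Phi(H)[-w]$ is a summand of the restriction of scalars of this sum, so it lies in $\sC_\qq$. Its Hodge realization becomes isomorphic to $H$ over $L$, and so is isomorphic to $H$.
\end{proof}

\section{Spaces of frames}\label{frames}

We keep the torus $T$ and the functor $\Phi$. A morphism $\xi:\Phi(H)[-k-1]\to h(X)$ realizes to a linear map from $H$ to the cocycles of degree $k+1$ in $A(X)$, defined up to homotopy. We denote this map also by $\xi$.

\begin{prop}\label{kill}
Let $X$ be a simply connected smooth affine variety. Let $H$ be an irreducible representation of $T$ of weight $w>k$ whose Hodge types satisfy $p,q<k$, and let $\xi:\Phi(H)[-k-1]\to h(X)$ be a morphism. For every $N$ there are
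\begin{enumerate}
\item an open subset $V\subset X\times\aaa^n$ whose complement has codimension at least two, and
\item a null-homotopy of the composition of $\xi$ with $h(X)\to h(V)$,
\end{enumerate}
such that the map $A(X)\otimes_\xi\Lambda H\to A(V)$ given by the realization of this null-homotopy extends to an $N$-equivalence
$$(A(X)\otimes_\xi\Lambda H)\otimes(\Lambda U,0)\to A(V).$$
Here $U$ is finite-dimensional and lies in degrees at least two.
\end{prop}

The proof uses an $h$-principle. For smooth $Z$ and no parameters it is a case of Aumonier's theorem \cite{Au}, and the method is that of Vassiliev \cite{Va} and Mostovoy \cite{Ms}. We need singular $Z$ and a parameter space, so we give the argument.

\begin{lemma}\label{hp}
Let $X$ be a quasi-projective manifold, $Z$ a projective variety, and $F$ a vector bundle on $X\times Z$. Let $\Theta\subset F$ be a Zariski closed, locally trivial subbundle whose fibres have codimension at least $\dim Z+2$. Let $W$ be a finite-dimensional space of sections of $F$ which surjects onto $\bigoplus_iF_{x,z_i}$ for every $x\in X$ and every set of at most $D+1$ points $z_i\in Z$.

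Let $V\subset X\times W$ be the set of pairs $(x,\sigma)$ such that $\sigma$ avoids $\Theta$ along $\{x\}\times Z$. Let $\Gamma\to X$ be the bundle whose fibre at $x$ is the space of continuous sections of $F\setminus\Theta$ over $\{x\}\times Z$. Then $V\to\Gamma$ induces isomorphisms on homology in degrees at most $D$.
\end{lemma}

\begin{proof}
Embed $Z$ semialgebraically in a Euclidean space so that any $2D$ distinct points are affinely independent. Let $W'\supset W$ be a finite-dimensional real vector space of continuous semialgebraic sections of $F$. Define $V'\subset X\times W'$ in the same way as $V$, and let $\Sigma'$ be its complement. Put $n'=\dim_\rr(X\times W')$ and $c=\dim_\rr W'/W$. Objects without a prime are those attached to $W$. We first compare $V$ with $V'$.

Call $z\in Z$ bad for $b=(x,\sigma)$ if $\sigma(x,z)\in\Theta$. Let $\widetilde\Sigma'$ be the set of pairs $(b,y)$, where $y$ is a convex combination of at most $D$ points that are bad for $b$. It is a locally compact semialgebraic set, and $\widetilde\Sigma'\to\Sigma'$ is proper and surjective. The fibre over $b$ is a simplex if $b$ has at most $D$ bad points.

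The tuples $(b,z_0,\dots,z_D)$ with distinct bad points $z_i$ form a set of real dimension at most $n'-4(D+1)$. Let $\Sigma''$ be the closure of its image in $\Sigma'$. Adding at most $D-1$ barycentric coordinates, we see that $\Sigma''$ and its preimage in $\widetilde\Sigma'$ both have dimension at most $n'-3D-5$. Off $\Sigma''$ the fibres are contractible. Therefore
\begin{equation}\label{res}
H^i_c(\Sigma')\cong H^i_c(\widetilde\Sigma')\qquad\text{for }i\geq n'-D-1.
\end{equation}

For a locally compact space $S'$ over $W'/W$ with fibre $S$ over $0$, the Thom class of $0\in W'/W$ defines a Gysin map $H^i_c(S)\to H^{i+c}_c(S')$. It is compatible with proper pull-back and with the long exact sequence of a closed subset. Filter $\widetilde\Sigma'$ by the number $m\leq D$ of vertices of the open simplex containing $y$. The $m$-th stratum is a bundle of affine spaces over the space recording $x$, $y$, and the values in $\Theta$ of $\sigma$ at the $m$ vertices. Each of these affine spaces surjects onto $W'/W$, by the hypothesis on $W$. So the Gysin map is the Thom isomorphism on each stratum, and it is an isomorphism for $\widetilde\Sigma'$.

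By (\ref{res}), the Gysin map for $\Sigma'$ is an isomorphism onto $H^i_c(\Sigma')$ for $i\geq n'-D-1$. The one for $X\times W'$ is an isomorphism in all degrees. By the five lemma and Poincar\'e duality, $H_l(V)\to H_l(V')$ is an isomorphism for $l\leq D$.

Now let $W_m$ be spanned by the products of elements of $W$ with real polynomials of degree at most $m$ on $Z$, and let $V_m\subset X\times W_m$ be the corresponding open set. By the Stone--Weierstrass theorem, $\bigcup W_m$ has dense image in the space of continuous sections over each $\{x\}\times Z$. Take a map from a finite complex to $\Gamma$, with a lift to some $V_m$ on a subcomplex. Using a partition of unity, we can approximate it uniformly by a map to some $V_{m'}$ which covers the same map to $X$ and extends the given lift. If the approximation is close enough, the linear homotopy stays in $\Gamma$. Thus $\varinjlim V_m\to\Gamma$ is a weak equivalence.
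\end{proof}

\begin{proof}[Proof of Proposition \ref{kill}]
Let $e$ be the largest index occurring in a Hodge type of $H$, so that $e\leq k-1$. Put
$$b=2e-w,\qquad j=w-k-1,\qquad M=\Phi(H)[-w].$$
Both $b$ and $j$ are nonnegative. The motive $M^\vee\otimes\LL^e$ realizes to $H^\vee(-e)$, which is effective of weight $b$. By Lemma \ref{chow}, it is a summand of $h(P)$ for a product $P$ of $b$ smooth projective curves. Let $C$ be a nodal plane cubic, so that $h(C)=\one\oplus\one[-1]\oplus\LL$. Set $Z=P\times C^j$. Then
\begin{equation}\label{dim}
\dim Z=b+j=2e-k-1\leq e-2.
\end{equation}

Since $\Phi(H)[-k-1]=M[j]$, the object $(\Phi(H)[-k-1])^\vee\otimes\LL^e$ is a summand of $h(Z)$. Therefore
\begin{equation}\label{summand}
\Hom(\Phi(H)[-k-1],h(X))\ \text{ is a direct summand of }\ H^{2e}(X\times Z,\qq(e)).
\end{equation}
Let $\eta$ be the class corresponding to $\xi$. If $v_\nu$ is a basis of $H$, then the Betti realization of $\eta$ has the form $\sum\xi(v_\nu)\times v_\nu^*$ with $v_\nu^*\in H^{b+j}(Z)$. The projection in (\ref{summand}) realizes to the slant product with the elements of a subspace $\iota(H)\subset H_{b+j}(Z)$, and $\eta/\iota(v)=\xi(v)$.

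\begin{claim}
For every $D$ there is a vector bundle $E$ on $X\times Z$, of rank $r\geq e$, with the following properties.
\begin{enumerate}
\item[(i)] In motivic cohomology, $c_e(E)=\lambda\eta$ with $\lambda\in\qq^*$, and $c_i(E)$ is divisible by $\eta$ for all $i\geq e$.
\item[(ii)] Some finite-dimensional space $W_0$ of sections of $E$ surjects onto $\bigoplus_iE_{x,z_i}$ for all $x$ and all sets of at most $D+1$ points $z_i$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
The class $\eta$ is the exterior product of a class in $H^{2e-j}(X\times P,\qq(e))$ with $j$ copies of a generator of $H^1(C,\qq(0))$. By (d), the first factor is the Chern character of an element of $K_j(X\times P)_\qq$. The generator of $H^1(C,\qq(0))$ is, up to a scalar, the Chern character of a generator of $K_{-1}(C)=\zz$. Multiplying these elements, we obtain $\kappa\in K_0(X\times Z)$ with $\ch(\kappa)=m\eta$ for some integer $m\neq0$.

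As $X\times Z$ is quasi-projective, $\kappa=[E_1]-[E_2]$ for vector bundles $E_1$ and $E_2$. Let $\sO(1)$ be the pull-back of a very ample line bundle on $Z$. It is ample, because $X$ is affine. Choose a surjection $\sO(-a)^{r}\to E_2$ with $r\geq e$, and call its kernel $E_3$. Put $E=(E_1\oplus E_3)(t)$. Then $[E]=\kappa\cdot[\sO(t)]+r[\sO(t-a)]$, and $E$ has rank $r$. Property (ii) holds for large $t$, since the sections of $\sO(D)$ separate any $D+1$ points of $Z$.

With $\ell=c_1(\sO(1))$, we have
$$\ch(E)=m\eta\exp(t\ell)+r\exp((t-a)\ell).$$
By Newton's identities,
$$c(E)=(1+(t-a)\ell)^r\,(1+\lambda\eta+\cdots),$$
where $\lambda=(-1)^{e-1}(e-1)!\,m$ and the omitted terms are multiples of $\eta$ of higher degree. The bundle $\sO(1)$ is pulled back from $\pp^{\dim Z}$, so $\ell^e=0$ by (\ref{dim}). This proves (i).
\end{proof}

Take $D=N+1$ and $s=r-e+1$. Let $F=E^{\oplus s}$ and $W=W_0^{\oplus s}$, and let $\Theta\subset F$ be the set of linearly dependent $s$-tuples. Its fibres have codimension $e$. By (\ref{dim}), Lemma \ref{hp} applies. It gives an open set $V\subset X\times W$, whose complement has codimension at least $e-\dim Z\geq2$, and an $N$-equivalence $A(\Gamma)\to A(V)$ over $A(X)$. The fibre of $\Gamma$ at $x$ is the space of continuous $s$-frames of $E$ over $\{x\}\times Z$.

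We now compute a model of $\Gamma$. The bundle of $s$-frames of $E$ is, up to homotopy, pulled back from $BU(e-1)\to BU(r)$. Rationally, this map is the homotopy fibre of
$$(c_e,\dots,c_r):BU(r)\to\prod_{i=e}^rK(\qq,2i).$$
The Stiefel manifold $U(r)/U(e-1)$ is $(2e-2)$-connected, and $\dim_\rr Z\leq2e-4$. So the fibres of $\Gamma$ are simply connected. By the results of Thom and Haefliger on spaces of sections \cite{Ha}, $\Gamma$ has the relative Sullivan model $A(X)\otimes\Lambda U'$, where
$$U'=\bigoplus_{i=e}^r\bigoplus_lH_l(Z).$$
The generator $u_{i,\gamma}$ attached to $\gamma\in H_l(Z)$ has degree $2i-1-l\geq3$, and $du_{i,\gamma}\in A(X)$ represents the slant product $c_i(E)/\gamma$. More precisely, the tautological frame on $\Gamma\times Z$ lifts $c_i(E)$ to a class $\tilde c_i$ in the relative cohomology of $\Gamma\times Z\to X\times Z$. The pair $(du_{i,\gamma},u_{i,\gamma})$ represents $\tilde c_i/\gamma$.

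Identify $v\in H$ with $\lambda^{-1}u_{e,\iota(v)}$. This element has degree $2e-1-(b+j)=k$, and by (i) its differential represents $\xi(v)$. Let $U$ be a graded complement of $H$ in $U'$. By (i) and the form of $\eta$, the class of $du$ lies in the ideal of $H^*(X)$ generated by $\xi(H)$, for every $u\in U$. So there are cocycles $a_\nu\in A(X)$ and an element $a_0\in A(X)$ such that $u-\sum a_\nu v_\nu-a_0$ is closed. After this change of generators, the model of $\Gamma$ becomes
\begin{equation}\label{model}
(A(X)\otimes_\xi\Lambda H)\otimes(\Lambda U,0).
\end{equation}

It remains to see that the generators $H$ come from a motivic null-homotopy. The bundle $E$ is pulled back from the universal quotient bundle on a Grassmannian $G$, which we may take to be as large as we like. Let $G'\to G$ be the bundle of $s$-frames of the universal bundle. The motivic class $c_e$ vanishes on $G'$ by the Whitney formula, so it lifts to the relative motivic cohomology of $G'\to G$. In Betti cohomology such a lift is unique, because $H^{2e-1}(G')=H^{2e-1}(BU(e-1))=0$.

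The tautological frame on $V\times Z$ is algebraic and gives a morphism $V\times Z\to G'$ over $G$. Pulling back, we get a relative motivic class for $V\times Z\to X\times Z$. It lifts $c_e(E)=\lambda\eta$, and it realizes to the restriction of $\tilde c_e$. Divide it by $\lambda$ and apply the projection in (\ref{summand}), with the fibre of $h(X)\to h(V)$ in place of $h(X)$. The result is a lift of $\xi$ to this fibre, that is, a null-homotopy of $\xi$ on $V$. Its realization sends $v$ to $\lambda^{-1}\tilde c_e/\iota(v)$, which is the relative class represented by the generator $v$ of (\ref{model}).
\end{proof}

\section{Simply connected symmetric products}\label{sym}

For a connected space $S$ of finite type, the cohomology of $\Sym^nS$ in low degrees is the free graded commutative algebra on $\widetilde H^*(S)$. The symmetric product of a variety is usually singular, and its smooth locus is not simply connected. We correct both defects with an affine modification.

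\begin{prop}\label{free}
Let $S$ be a simply connected quasi-projective manifold of positive dimension, and let $R=\Lambda\widetilde H^*(S)$. For every $N$ there are a simply connected quasi-projective manifold $V$ and a finite correspondence from $V$ to $S$ such that the induced map $\widetilde H^*(S)\to H^*(V)$ extends to an isomorphism $R\to H^*(V)$ in degrees at most $N+1$. If $S$ is rational, so is $V$.
\end{prop}

\begin{proof}
Take $m,n\geq N+5$ and put $S'=S\times\aaa^m$. In this proof, all statements about cohomology refer to degrees at most $N+1$.

Let $\mathcal H$ be the open subset of the Hilbert scheme of $n$ points of $S'$ parametrizing subschemes whose support has at least $n-1$ points. It is smooth, and the nonreduced subschemes form a smooth divisor $\Delta$. The universal subscheme is a finite correspondence from $\mathcal H$ to $S$. It gives an algebra map $R\to H^*(\mathcal H)$, which factors through $H^*(\Sym^nS)$.

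Let $J\to\mathcal H$ be the $\gm$-torsor of generators of the determinant of the universal algebra. The discriminant of the trace form is a regular function $t$ on $J$, homogeneous of degree two. It vanishes to first order along the preimage $J_\Delta$ of $\Delta$, and nowhere else. Fix $s_0\in S$. Let $B\subset J_\Delta$ be the smooth connected subvariety where the double point is supported in $\{s_0\}\times\aaa^m$.

Define $V$ to be the blow-up of $J$ along $B$, minus the strict transform of $J_\Delta$. On $V$, the function $t$ vanishes to first order along a smooth divisor $V_0$, which is a bundle of affine spaces over $B$. Moreover $V\setminus V_0=J\setminus J_\Delta$. The variety $V$ is birational to $\Sym^nS'\times\aaa^1$, which is rational if $S$ is \cite{Ma}.

The map $t:V\setminus V_0\to\cc^*$ is a fibre bundle. Its fibre is the quotient of the ordered configuration space of $n$ points in $S'$ by the alternating group $\mathfrak A_n$. The diagonals have codimension at least $m$, so the fibre has fundamental group $\mathfrak A_n$ and cohomology $H^*(S^n)^{\mathfrak A_n}$. A monomial of degree at most $N+1$ in $H^*(S)^{\otimes n}$ has at least two factors equal to $1$, so it is fixed by a transposition. Hence the invariants under $\mathfrak A_n$ are the invariants under $\mathfrak S_n$, and these form $R$. By the Wang sequence,
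$$H^*(V\setminus V_0)=R\oplus R\cdot d\log t.$$

Next we compute the cohomology of $V_0$. The divisor $\Delta$ is a bundle of projectivized tangent spaces of $S'$, and the determinant line bundle has degree one on its fibres. So $B$ is a bundle with fibre $\cc^{\dim S'}\setminus0$ over the space recording the position of the double point in $\aaa^m$ and the other $n-2$ points. That space is open in the product of $\aaa^m$ with the unordered configuration space of $n-2$ points in $S'$, and its complement has codimension at least $m$. Reduced cohomology classes of $S$ vanish at $s_0$, so the double point does not contribute to the map from $R$. It follows that $R\to H^*(B)=H^*(V_0)$ is an isomorphism.

The residue map $H^i(V\setminus V_0)\to H^{i-1}(V_0)$ kills $R$ and sends $a\cdot d\log t$ to $\pm a$. It is therefore surjective with kernel $R$. The Gysin sequence gives $H^*(V)=R$.

Finally, $\pi_1(V\setminus V_0)$ is an extension of $\zz$ by $\mathfrak A_n$, and $\pi_1(V)$ is its quotient by the normal closure of a meridian $\gamma$ of $V_0$. A small disc transverse to $V_0$ maps to a disc transverse to $J_\Delta$, since $t$ is a coordinate on it. So $\gamma$ maps to a generator of $\zz$ and acts on $\mathfrak A_n$ as conjugation by a transposition. As $\mathfrak A_n$ is simple, the commutators $[\gamma,a]$ with $a\in\mathfrak A_n$ normally generate it. Thus $\pi_1(V)$ is trivial.
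\end{proof}

\section{Realization of Hodge algebras}\label{end}

\begin{proof}[Proof of (2)$\Rightarrow$(1) in Theorem \ref{main}]
Put $\sM=\sM_N(Y)$. By Lemma \ref{cm}, we may assume that its Mumford--Tate group is a torus $T$. Let $\Phi$ be the functor of Proposition \ref{lift}. Since representations of $T$ are semisimple, $\sM$ is obtained from $\qq$ by finitely many extensions
$$\sM'\subset\sM''=\sM'\otimes_d\Lambda H,$$
where $H$ is an irreducible representation of $T$ placed in a degree $k\geq2$.

We prove by induction that for each stage $\sM'$ there are a variety $X$ and a morphism of commutative algebras $\phi:\Phi(\sM')\to h(X)$ with the following properties.
\begin{enumerate}
\item[(A)] $X$ is a simply connected smooth rational affine variety with no logarithmic forms up to degree $N$.
\item[(B)] The realization $\beta\phi:\sM'\to A(X)$ extends to an $N$-equivalence $\sM'\otimes(\Lambda U,0)\to A(X)$, with $U$ finite-dimensional and in degrees at least two.
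\end{enumerate}
For $\sM'=\qq$, take a point. In the inductive step it suffices to find a quasi-projective variety. Indeed, by Jouanolou's construction \cite{Jo} it is the base of a Zariski locally trivial bundle of affine spaces with affine total space. Passing to this bundle preserves rationality, the homotopy type, the motive and the mixed Hodge structure. Let $w$ be the weight of $H$. By admissibility, $w\geq k$.

Case 1, $w=k$. All weights in degree $k+1$ are at least $k+1$, so $dH=0$. Let $a$ be the smallest index occurring in a Hodge type of $H$. By (\ref{strict}), $a\geq1$. By Lemma \ref{chow}, $\Phi(H)[-k]$ is a summand of $h(P)\otimes\LL^a$ for a product of curves $P$. Embed $P$ in a projective space with codimension greater than $a$, and let $S$ be the blow-up along $P$. Then $S$ is rational and simply connected, and $\Phi(H)[-k]$ is a summand of $h(S)$.

Let $V$ be given by Proposition \ref{free}. The finite correspondence gives a morphism $\Phi(H)[-k]\to h(V)$, and hence a morphism of algebras
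$$\Phi(\Lambda H)=\Sym(\Phi(H)[-k])\to h(V).$$
Its realization extends to an $N$-equivalence $(\Lambda\widetilde H^*(S),0)\to A(V)$, in which $H$ is a subspace of the generators. The correspondence acts by morphisms of mixed Hodge structures, and $F^iH^i(S)=0$ for $i>0$. So $F^iH^i(V)=0$ for $1\leq i\leq N$. By the K\"unneth formula, $X\times V$ has the required properties for $\sM''=\sM'\otimes(\Lambda H,0)$.

Case 2, $w>k$. Let $\xi$ be the composition
$$\Phi(H)[-k-1]\xrightarrow{\ \Phi(d)\ }\Phi(\sM')\xrightarrow{\ \phi\ }h(X),$$
and let $V\subset X\times\aaa^n$ be given by Proposition \ref{kill}. It is rational, and it is simply connected because its complement has codimension at least two. For the same reason, a logarithmic form on $V$ extends to $X\times\aaa^n$. The extension is again logarithmic, as one checks at the generic points of the boundary divisors of a compactification. So $V$ has no logarithmic forms up to degree $N$.

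The algebra $\sM''$ is the homotopy pushout of $\qq\leftarrow\Sym(H[-k-1])\to\sM'$, and $\Phi$ preserves free algebras and pushouts. Hence the null-homotopy of $\xi$ on $V$ extends $\phi$ to a morphism $\Phi(\sM'')\to h(V)$. Its realization is the composition
$$\sM'\otimes_d\Lambda H\to A(X)\otimes_\xi\Lambda H\to A(V).$$
By (B), the first map extends to an $N$-equivalence after tensoring its source with $(\Lambda U,0)$. By Proposition \ref{kill}, the second map does so after tensoring with another algebra of the same kind. This proves (B) for $\sM''$ and completes the induction.

At the last stage we have an $N$-equivalence $\sM\otimes(\Lambda U,0)\to A(X)$. It remains an $N$-equivalence if we discard the elements of $U$ of degree greater than $N$. Thus $\sM_N(X)\cong\sM\otimes(\Lambda U^{\leq N},0)$, which is $\sM_N(Y\times K)$ for $K=\prod_{k=2}^NK(\zz,k)^{\dim U^k}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rings}]
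Admissibility gives $H^1=0$. By Lemma \ref{minimal}, the part of the minimal model of $(H,0)$ generated in degrees at most $N$ is an admissible Hodge algebra $\sM$. The preceding proof applies to $\sM$, and $H^*(\sM)$ agrees with $H$ in degrees at most $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
A connected sum of simply connected formal manifolds is formal. The ring $H^*(Y)$ is generated by $x,y$ in degree $2$, by $a$ in degree $3$ and by $b$ in degree $5$. They satisfy
$$xy=xa=ya=xb=yb=0,\qquad x^4=y^4=ab\neq0.$$
Giving $H^k(Y)$ the type $(k,k)$ makes it a Hodge algebra satisfying (\ref{weak}).

Suppose that $V$ has the rational $N$-type of $Y\times K$. The algebra $\sM_N(Y)$ has no factor $(\Lambda z,0)$. Indeed, the class of $z$ would be indecomposable, hence of degree $2$, $3$ or $5$. We would have $za\neq0$ in the first case and $zx\neq0$ in the other two, contrary to the relations. By Morgan's theorem and Lemmas \ref{minimal} and \ref{cancel}, we may therefore regard $H^*(Y)$ as a Hodge subalgebra of $\Gr^WH^*(V)$ in degrees at most $8$.

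The only quadratic relation in $H^2(Y)$ is $xy=0$, so the connected Mumford--Tate group preserves the lines through $x$ and $y$. Thus each of $x,y,a,b$ has a type of the form $(p,p)$. By (\ref{weak}), $p\geq2$ for $a$ and $p\geq3$ for $b$. The relation $x^4=y^4=ab$ then forces $x$ and $y$ to have type $(2,2)$.

Deligne's splitting identifies the algebras $\Gr^WH^*(V,\cc)$ and $H^*(V,\cc)$, and the subalgebra $\bigoplus_kF^kH^k(V)$ is the algebra of logarithmic forms. So $V$ carries holomorphic $2$-forms $x$ and $y\neq0$ with $x\wedge y=0$ and $x^{\wedge4}\neq0$. At a general point, $x$ has rank at least $8$, and exterior multiplication by such a form is injective on $2$-forms. Hence $y=0$, a contradiction.
\end{proof}

\end{document}
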